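\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Sch}{\mathcal{S}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cl}{\mathsf{c}}
\newcommand{\app}{u^{\mathrm{app}}}
\newcommand{\ext}{V^{\mathrm{ext}}}
\newcommand{\Fin}{F^{\mathrm{in}}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\def\le{\leqslant}
\def\ge{\geqslant}
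\def\d{\partial}
\def\g{\gamma}

\begin{document}
\title[Non-uniqueness for the Hartree equation]{Non-uniqueness for the
energy-supercritical Hartree equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Hartree equation with kernel $|x|^{-\g}$,
$5<\g\le n-2$, has uncountably many solutions with the same small
initial datum in $H^s$, for $s$ arbitrarily close to the scaling index
from below. These solutions conserve mass and energy, and the
nonlinearity may be defocusing. At the scaling index, uniqueness
holds. The proof relies on geometrical optics through caustics: an
infinite chain of focusing beams carries a deflection from infinitely
small scales up to a fixed scale.
\end{abstract}
\maketitle

\section{Introduction}

We study the Cauchy problem
\begin{equation}\label{eq:H}
 i\d_tu+\frac12\Delta u=\lambda\big(|x|^{-\g}*|u|^2\big)u,\qquad
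 u_{|t=0}=u_0,\qquad x\in\R^n,
\end{equation}
with $0<\g<n$ and $\lambda\in\R\setminus\{0\}$. For $\g=n-2$, this is
the Schr\"odinger--Poisson system. Smooth solutions conserve the mass
$\norm{u}_{L^2}^2$ and the energy
\[
 E(u)=\frac12\norm{\nabla u}_{L^2}^2+\frac\lambda2\iint
 \frac{|u(x)|^2|u(\tilde x)|^2}{|x-\tilde x|^\g}\,dx\,d\tilde x .
\]
The scaling index is $s_c=\g/2-1$. For $\g>2$, the problem is locally
well-posed in $H^s$ when $s\ge s_c$ \cite{MXZ}. If $\lambda>0$, finite
energy solutions are global for $\g<4$ \cite{GV}, and for $\g=4$
\cite{MXZ2}. For $\g>4$ we have $s_c>1$, and the conservation laws only
provide weak solutions, by compactness.

\smallbreak
Carles and Masaki \cite{CM} justified WKB analysis for the semiclassical
version of \eqref{eq:H}, for $\g\le n-2$ and before caustics appear.
They inferred norm inflation with a loss of regularity for $0<s<s_c$
\cite[Corollary~1.9]{CM}, in the line of \cite{CCT,Lebeau}; see also
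\cite{AC}. Such results show that some norms of the solution become
large. They do not say whether a supercritical datum still determines
the solution. We show that it does not, even when $\lambda>0$ and the
energy is finite and conserved.

\smallbreak
For Schr\"odinger equations with a local nonlinearity, weak--strong
uniqueness was studied in \cite{Struwe}, and weak solutions of the
defocusing energy-critical equation are unique \cite{CHS}.
Non-uniqueness has been obtained for very rough periodic solutions
\cite{Christ,Peng}, and for the complex Ginzburg--Landau equation
\cite{DS}. We know of no such result for \eqref{eq:H}. The Hartree term
smooths out interactions between distant frequencies, so an instability
has to come from the deflection of rays.

The closest work is that of Huang, Wu and Xiong \cite{HWX} on the
Vlasov--Poisson system. There, a displacement is passed from packet to
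packet by the Coulomb field, and is amplified by auxiliary fast beams.
The idea of producing non-uniqueness by a cascade from small to large
scales is used for the Navier--Stokes equations in \cite{CP,HQSZ}. We
follow the same general pattern. Our amplifier is different, and all
the beams belong to a single wave function, so that we must control
their interferences.

\begin{assumption}\label{as}
We suppose $5<\g\le n-2$ (hence $n\ge8$), $\lambda\ne0$, and
$\g/4\le s<s_c$.
\end{assumption}

For $s\ge\g/4$, the Hardy--Littlewood--Sobolev inequality shows that
the nonlinearity is continuous from $H^s$ to $H^{-s}$. Solutions in
$C([0,T];H^s)$ are understood in the sense of distributions. Under
Assumption~\ref{as}, the energy is continuous on $H^s$.

\begin{theorem}\label{thm}
Under Assumption~\ref{as}, there exists a compactly supported
$u_0\in H^s(\R^n)$, smooth away from the origin and arbitrarily small
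in $H^s$, and a family of solutions to \eqref{eq:H} in $C([0,1];H^s)$,
such that:
\begin{enumerate}
\item For every $T\in\,]0,1]$, the restrictions of these solutions to
 $[0,T]$ form an uncountable set.
\item Each solution conserves mass and energy.
\item Each solution is the limit in $C([0,1];H^s)$ of solutions which
 belong to $C([0,1];H^\infty)$ and have data in $C_0^\infty(\R^n)$.
\end{enumerate}
\end{theorem}

The restriction $s<s_c$ is sharp, by a standard argument.

\begin{proposition}\label{prop:uniq}
If $4\le\g<n$, then \eqref{eq:H} has at most one solution in
$C([0,T];H^{s_c})$.
\end{proposition}

Taking $\lambda>0$ and $\g=n-2$ in Theorem~\ref{thm}, we obtain:

\begin{corollary}
In every dimension $n\ge8$, finite energy solutions to the repulsive
Schr\"odinger--Poisson system are not unique, even among those which
conserve the energy.
\end{corollary}

The next consequence should be compared with norm inflation: the
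instability is seen by a fixed test function, at a fixed time.

\begin{corollary}\label{cor:inst}
Under Assumption~\ref{as}, there is a sequence of data in
$C_0^\infty(\R^n)$ which converges in $H^s$, such that the
corresponding smooth solutions exist on $[0,1]$, are bounded in
$C([0,1];H^s)$, and do not converge in $\mathcal D'(]0,1[\times\R^n)$.
\end{corollary}

\begin{remark}
We do not reach the whole energy-supercritical range: the case
$4<\g\le5$ is left open, as is $2<\g\le 4$. The condition $\g>5$ is
needed in the first step of \S\ref{sec:modelproof}. The condition
$\g\le n-2$ means that the potential gains two derivatives, a property
which is also central in \cite{CM}.
\end{remark}

We describe the construction in \S\ref{sec:strategy}, and gather phase
space estimates in \S\ref{sec:prelim}. The amplifier is analyzed on a
model problem in \S\ref{sec:model}. In \S\ref{sec:app}, we build an
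approximate solution. Theorem~\ref{thm} and Corollary~\ref{cor:inst}
are proved in \S\ref{sec:exact}, and Proposition~\ref{prop:uniq} in
\S\ref{sec:uniq}.

\section{General strategy}\label{sec:strategy}

Set $d=n-2$ and $\beta=\g-2$, so that $3<\beta\le d-2$. We write
$x=(x',y)\in\R^d\times\R^2$, with dual variables $(\xi',\eta)$, and
identify $\R^2$ with $\mathbb C$, $e_1=1$. We split further
\[
 x'=(x_0,x_1,x_2)\in E_0\oplus E_1\oplus E_2=\R^{d-4}\oplus\R^2\oplus\R^2,
\]
and fix a unit vector $e\in E_0$. Note that $\dim E_0\ge2$. Let
$D=-i\nabla$. After multiplying $u$ by a constant, the potential in
\eqref{eq:H} is $V[|u|^2]$, where
\[
 V[f]=\varsigma|D|^{\beta-d}f,\qquad \varsigma=\operatorname{sign}\lambda .
\]

Fix $s'\in\,]s,s_c[$ and $\mu\in\,]1,1.02]$ such that
\begin{equation}\label{eq:mu}
 \mu^{1+s'}<2^{s_c-s'},\qquad \mu^{n+1}<2 .
\end{equation}
Set $R_k=2^{-k}$, $T_k=4^{-k}$, $\ell_k=\mu^k$ and $\varrho=\mu/2$. The
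solution is essentially a sum of waves $u_k$, called \emph{levels}.
Level $k$ is a plate, of size $R_k$ in $x'$ and $\ell_kR_k$ in $y$,
whose center moves in the plane $x'=0$ along
\[
 Y_k(t)=w\,(i\varrho)^k\Big(\frac1{1-i\varrho}+\frac{t/T_k}{4i\varrho-1}\Big),
 \qquad v_k=\dot Y_k .
\]
Let $\mathcal O(x_0,x_1,x_2,y)=(x_0,x_2,x_1,iy)$. We write
\begin{equation}\label{eq:ansatz}
 u_k=\frac{\sqrt M\,e^{i(v_k\cdot y-|v_k|^2t/2)}}{R_k^{(n-\g+2)/2}}\,
 \psi_k\Big(\frac t{T_k},\mathcal O^{-k}\Big(\frac{x'}{R_k},
 \frac{y-Y_k(t)}{\ell_kR_k}\Big)\Big).
\end{equation}
The constants $w$ and $M$ are fixed in \S\ref{sec:model}. In the
variables of level $k$, with $\tau=t/T_k$ and $\ell=\ell_k$, the
equation becomes
\begin{equation}\label{eq:ell}
 i\d_\tau\psi+\frac12\Delta_\ell\psi=V_\ell[|\psi|^2]\psi,
\end{equation}
where
\[
 \Delta_\ell=\Delta'+\ell^{-2}\Delta_y,\qquad
 V_\ell=\varsigma M\big(|D'|^2+\ell^{-2}|D_y|^2\big)^{(\beta-d)/2}.
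\]
For $\ell=\infty$, the variable $y$ is only a parameter. We call
$e^{-i\tau\Delta_\ell/2}\psi(\tau)$ the \emph{profile} of $\psi$.

\smallbreak
Level $k$ meets level $k+1$ at $\tau=1$, level $k-1$ at $\tau=4$, and
no other level. In the first collision, we call level $k$ the
\emph{probe} and level $k+1$ the \emph{signal}. In the variables of
the probe, the signal is $e^{i\varphi}\cT\psi_{k+1}$ up to a constant
phase, where $\varphi=w\ell^2y_1-w^2\ell^2\tau/2$ and
\[
 \cT\psi(\tau,x)=2^{(n-\g+2)/2}\,\psi\Big(4\tau,\mathcal O^{-1}
 \Big(2x',\frac{y-w(\tau-1)e_1}{\varrho}\Big)\Big).
\]

The mechanism is the following. In the variable $x'$, each level is an
astigmatic Gaussian beam, which focuses in $E_1$ near $\tau=1$ and in
$E_2$ near $\tau=4$. Away from these two caustics, it is so dilute that
it propagates linearly. At a caustic, it creates a strong potential
for a short time. If the signal has been deflected in the direction
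$\pm e$, this potential deflects the probe, which is the next signal.
The gain can be chosen larger than one, so a deflection of fixed
relative size is transmitted from $k=\infty$ to any given level. The
initial datum is invariant under the rotations of $E_0$, and the
solution is not.

Since $\ell_k$ is a negative power of $T_k$, we can make the error of
the approximation $O(t^\infty)$. The potential is $O(1/t)$, so this is
enough to find an exact solution nearby.

\section{Preliminary estimates}\label{sec:prelim}

Let $g$ be a centered Gaussian on $\R^N$, with $\norm g_{L^2}=1$. For a
real linear form $\zeta=\xi\cdot x+q\cdot D$, set
$|\zeta|=\norm{\zeta g}_{L^2}$. Then
\begin{equation}\label{eq:weyl}
 \langle e^{i\zeta}g,g\rangle=e^{-|\zeta|^2/2},\qquad
 e^{i\zeta}e^{i\tilde\zeta}=e^{-i\omega(\zeta,\tilde\zeta)}e^{i\tilde\zeta}e^{i\zeta},
\end{equation}
where $\omega(\zeta,\tilde\zeta)=\xi\cdot\tilde q-q\cdot\tilde\xi$
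satisfies $|\omega|\le2|\zeta||\tilde\zeta|$. Let $\A_m$ be the Banach
algebra of the operators
\[
 S=\int e^{i\zeta}\,d\mathsf m(\zeta),\qquad
 \norm S_m=\int(1+|\zeta|)^m\,d|\mathsf m|(\zeta)<\infty,
\]
where $\mathsf m$ is a complex measure. Let $X_m=\A_mg$, with the
quotient norm. This is Feichtinger's weighted modulation space $M^1$,
and we use the following facts \cite[Chapters 9, 11, 12]{Gro}.
\begin{itemize}
\item Another Gaussian gives an equivalent norm, and
 $\bigcap_mX_m=\Sch(\R^N)$. The norm of $X_{m+1}$ is equivalent to
 $\norm f_{X_m}+\norm{xf}_{X_m}+\norm{Df}_{X_m}$.
\item The short-time Fourier transform gives a representation $f=Sg$
 with $\norm S_m\le C_m\norm f_{X_m}$ for all $m$ simultaneously.
\item All Gaussians are metaplectically equivalent. Hence the
 constants above which involve a single Gaussian and the quantities
 $|\zeta|$, $\norm\cdot_m$, $\norm\cdot_{X_m}$ do not depend on $g$.
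\end{itemize}
In particular, Taylor's formula gives, uniformly in $g$,
\begin{equation}\label{eq:taylor}
 \norm{\zeta g}_{X_2}\le C|\zeta|,\qquad
 \norm{e^{i\zeta}g-g-i\zeta g}_{X_2}\le C|\zeta|^2 .
\end{equation}

Let $x(t)=x+tD$. A potential $W$ acts on profiles as
\[
 W^t:=e^{-it\Delta/2}We^{it\Delta/2}=(2\pi)^{-N}\int\widehat W(\xi)
 e^{i\xi\cdot x(t)}d\xi .
\]
If $\psi_1,\psi_2$ have profiles $f_1,f_2$, the Fourier transform of
$\psi_1\bar\psi_2$ is $\langle e^{-i\xi\cdot x(t)}f_1,f_2\rangle$. The
same holds for $\Delta_\ell$, with $x(t)=(x'+tD',y+t\ell^{-2}D_y)$.

\begin{lemma}\label{lem:pot}
Suppose that $|\xi\cdot x(t)|^2=\sum_iL_i^2|\xi_i|^2$ for an orthogonal
splitting $\xi=(\xi_i)$, $\xi_i\in\R^{N_i}$. Let $0<b_i\le N_i$. Then,
with $C$ independent of $g$ and $t$,
\begin{multline*}
 \int\prod_i|\xi_i|^{b_i-N_i}\,(1+|\xi\cdot x(t)|)^m
 \big|\langle e^{-i\xi\cdot x(t)}f_1,f_2\rangle\big|\,d\xi\\
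 \le C\prod_iL_i^{-b_i}\big(\norm{f_1}_{X_m}\norm{f_2}_{X_0}
 +\norm{f_1}_{X_0}\norm{f_2}_{X_m}\big).
\end{multline*}
The weight $\prod_i|\xi_i|^{b_i-N_i}$ may be replaced by the smaller
weight $|\xi|^{b-N}$, $b=\sum b_i$.
\end{lemma}

\begin{proof}
By superposition, we may take $f_j=e^{i\zeta_j}g$. Let
$\zeta=\xi\cdot x(t)$ and $\rho=|\zeta-\zeta_1+\zeta_2|$. The scalar
product has modulus $e^{-\rho^2/2}$, and
\[
 (1+|\zeta|)^m\le C\big((1+|\zeta_1|)^m+(1+|\zeta_2|)^m\big)e^{\rho^2/4}.
\]
By orthogonal projection, $\rho^2\ge\sum L_i^2|\xi_i-\xi_i^*|^2$ for
some $\xi^*$ independent of $\xi$. Finally,
$\int|\xi_i|^{b_i-N_i}e^{-L_i^2|\xi_i-\xi_i^*|^2/4}d\xi_i\le CL_i^{-b_i}$.
\end{proof}

Since $d-\beta\ge2$, we have
$(1+|\xi'|)^2|\xi'|^{\beta-d}\le C(1+|\xi'|^{\beta-d})$. So for a fixed
Gaussian on $\R^d$, the operator of multiplication by
$V_\infty[f_1\bar f_2]$ satisfies
\begin{equation}\label{eq:gain}
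 \norm{V_\infty[f_1\bar f_2]}_{m+2}\le C\big(\norm{f_1}_{X_m}\norm{f_2}_{X_0}
 +\norm{f_1}_{X_0}\norm{f_2}_{X_m}\big).
\end{equation}

The next lemma says that a large but slowly varying potential acts on
$g$ as a translation in phase space.

\begin{lemma}\label{lem:kick}
Let $H=\int e^{i\zeta}d\mathsf m\in\A_2$ be self-adjoint, with
\[
 \int|\zeta|\,d|\mathsf m|\le A,\qquad
 \int|\zeta|^2d|\mathsf m|\le\varepsilon\le1 .
\]
Set $\zeta_*=i\int\zeta\,d\mathsf m$. Then for some $\theta\in\R$,
$\norm{e^{-iH}g-e^{i\theta}e^{-i\zeta_*}g}_{X_2}\le C(A)\varepsilon$.
\end{lemma}

\begin{proof}
For a real linear form $\alpha$, \eqref{eq:weyl} and \eqref{eq:taylor}
yield
\[
 He^{i\alpha}g=e^{i\alpha}\big(c(\alpha)+\zeta_*(\alpha)\big)g+r,\qquad
 \norm r_{X_2}\le C\varepsilon(1+|\alpha|)^2 .
\]
Here $c(\alpha)=\int e^{-i\omega(\zeta,\alpha)}d\mathsf m$ and
$\zeta_*(\alpha)=i\int e^{-i\omega(\zeta,\alpha)}\zeta\,d\mathsf m$ are
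real, because $H$ is self-adjoint. The map
$\alpha\mapsto\zeta_*(\alpha)$ is bounded by $A$, and is
$2\varepsilon$-Lipschitz. Solve $\dot\alpha=-\zeta_*(\alpha)$ on
$[0,1]$. For a suitable real $\theta(t)$ with $\theta(0)=0$, the
function $f=e^{i\theta}e^{i\alpha}g$ solves $i\dot f=Hf$, up to an error
bounded in $X_2$ by $C(A)\varepsilon(1+|\alpha(0)|)^2$.

Let $\mathsf n(t)$ be the norm of $e^{-itH}$ on $X_2$. Duhamel's
formula and superposition over $\alpha(0)$ give
$\mathsf n(t)\le(1+A)^2+C(A)\varepsilon\int_0^t\mathsf n$, hence
$\mathsf n\le C(A)$ on $[0,1]$. Now take $\alpha(0)=0$. Then
$\alpha(1)=-\zeta_*+O(A\varepsilon)$, and Duhamel's formula gives the
lemma.
\end{proof}

\section{The model problem}\label{sec:model}

\subsection{Statement}
In this section $\ell=\infty$, and the time variable is denoted by $t$.
For $t\le1/2$, the probe $\psi$ solves \eqref{eq:ell}. For
$1/2\le t\le2$, it is coupled to the signal $\phi=\cT\psi'$ by
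\begin{equation}\label{eq:model}
 \left\{\begin{aligned}
 i\d_t\psi+\tfrac12\Delta'\psi&=V_\infty[|\psi|^2+|\phi|^2]\psi,\\
 i(\d_t+w\d_{y_1})\phi+\tfrac12\Delta'\phi&=V_\infty[|\psi|^2+|\phi|^2]\phi .
 \end{aligned}\right.
\end{equation}
This corresponds to the interval $[2,8]$ for $\psi'$.

Let $B>0$, and let $1\ll\Gamma\ll U$. We set
\[
 w=\Gamma^6U,\qquad M=B\,\Gamma^{\beta+6}U^2w .
\]
Let $g$ be the normalized tensor product of the Gaussians
$e^{-it_j\Delta/2}e^{-\sigma_j^2|x_j|^2}$ on $E_j$, where
\[
 (\sigma_0,\sigma_1,\sigma_2)=(\Gamma,\Gamma^3U,U),\qquad
 (t_0,t_1,t_2)=\Big(1,\;1-\frac1{\Gamma^5U},\;4+\frac{3\Gamma}U\Big).
\]
The spaces $\A_m$ and $X_m$ refer to this Gaussian. We have
\[
 |\xi\cdot x'(t)|^2=\sum_jL_j(t)^2|\xi_j|^2,\qquad
 L_j(t)^2=\frac1{4\sigma_j^2}+\sigma_j^2(t-t_j)^2 .
\]
Let $Z=\Gamma\,e\cdot x'(1)$. Then $|Z|=1/2$, and $e^{i\kappa Z}$ is a
kick of momentum $\kappa\Gamma e$ at time $1$.

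Fix $\chi_0\in C_0^\infty(]-1,1[;[0,1])$, equal to $1$ on
$[-\frac12,\frac12]$. Set $\chi(y)=\chi_0(y_1)\chi_0(4y_2)$ and
$Q=[-1,1]\times[-\frac14,\frac14]$. Given $0<\kappa_1<\kappa_2$, let
$\cC_\delta$ be the set of all $F\in L^\infty(\R^2_y;X_2)$ such that:
\begin{itemize}
\item $F$ vanishes for $y\notin Q$, and is invariant under
 $x_0\mapsto2(x_0\cdot e)e-x_0$.
\item There are measurable real functions $\theta$ and $\kappa$, with
 $\kappa$ of constant sign and $\kappa_1\le|\kappa|\le\kappa_2$, such
 that for $y\in Q$,
 \[
  \norm{F(y)-\chi(y)e^{i\theta(y)}e^{i\kappa(y)Z}g}_{X_2}\le\delta .
 \]
\end{itemize}

\begin{proposition}\label{prop:model}
One can choose $B,\kappa_1,\kappa_2,\delta,\Gamma$, an arbitrarily
large $U$, and $\Fin\in\Sch(\R^n)$, supported in $\{y\in Q\}$ and
invariant under the isometries of $E_0$, with the following properties.
Let $\psi(0)=\Fin$ or $0$, and let the profile $F'$ of $\psi'$ at time
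$2$ belong to $\cC_\delta\cup\{0\}$.
\begin{enumerate}
\item The profiles of $\psi$ on $[0,2]$ and of $\psi'$ on $[2,8]$ exist,
 and are bounded in $L^\infty_yX_2$ uniformly in $F'$.
\item If $\psi(0)=\Fin$ and $F'\in\cC_\delta$, the profile of $\psi$ at
 time $2$ belongs to $\cC_{\delta/2}$. The same holds if
 $\psi(0)=e^{i\kappa_1Z}\Fin$ and $F'=0$.
\item If the profile of a solution to \eqref{eq:ell} at time $8$ is at
 distance at most $1$ from that of $\psi'$ in $L^\infty_yX_0$, then it
 remains uniformly bounded in $L^\infty_yX_0$ on $[8,\infty[$.
\item There is $c_0>0$ such that
 $|\langle e\cdot D'F,F\rangle_{L^2(\R^n)}|\ge c_0$ for all
 $F\in\cC_\delta$.
\end{enumerate}
\end{proposition}

\subsection{Proof of Proposition~\ref{prop:model}}\label{sec:modelproof}
The supports in $y$ are transported. They can only overlap for
$t\in J:=[1-2/w,1+2/w]$, so we may switch off the coupling outside $J$.
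In the variables of the probe, the widths attached to the signal are
$(L_0',L_1',L_2')=\frac12(L_0,L_2,L_1)(4t)$. For $t\in J$ and
$U\ge U_0(\Gamma)$,
\begin{equation}\label{eq:widths}
 \begin{aligned}
 (L_0,L_1,L_2)&=\big(\tfrac12\Gamma^{-1},\Gamma^{-2},3U\big)\big(1+O(1/\Gamma)\big),\\
 (L_0',L_1',L_2')&=\tfrac32\big(\Gamma,\Gamma,\Gamma^3U\big)\big(1+O(1/\Gamma)\big),
 \end{aligned}
\end{equation}
componentwise. In the first two steps, constants may depend on all the
parameters except $U$.

\smallbreak
\noindent{\bf Step 1: concentration in time.}
Let $\vartheta=\frac14\min(1,\beta-3)>0$, and
$H_t(f)=\big(V_\infty[|e^{it\Delta'/2}f|^2]\big)^t$. Consider first
$t\in[0,2]$. For $\zeta=\xi\cdot x'(1)+q\cdot D'$ and
$S=\int e^{i\zeta}d\mathsf m$, set
\[
 \varpi(\zeta)=U^{-1/2}|\xi|+U^{1/2}|q|,\qquad
 [S]=\int(1+|\zeta|)^2\varpi(\zeta)^\vartheta\,d|\mathsf m| .
\]
Let $r=U|t-t_1|$. We have $L_0\gtrsim1$, $L_1\ge r$, $L_2\gtrsim U$,
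$M\lesssim U^3$, and
$\varpi(\xi\cdot x'(t))\lesssim U^{-1/2}(1+r)|\xi|$. Apply
Lemma~\ref{lem:pot} with
\[
 b\in\{\beta,\beta+\vartheta\},\qquad b_2=2,\qquad
 b_1\in\{\tfrac12,1+2\vartheta\},\qquad b_0=b-2-b_1 .
\]
This is allowed, since $3<\beta\le d-2$ implies $0<b_0\le d-4$. We get
\begin{equation}\label{eq:Ht}
 \norm{H_t(f)}_2+U^{\vartheta/2}[H_t(f)]\le C\mathfrak b(t)\norm f_{X_2}^2,
\end{equation}
where $\mathfrak b=U(1+r)^\vartheta\min(r^{-1/2},r^{-1-2\vartheta})$.
The bilinear version holds too, and so does the version in $\A_0$ and
$X_0$.

For $t\ge2$, we exchange the indices $1$ and $2$, take $r=U|t-t_2|$,
and use $x'(4)$ instead of $x'(1)$ in the definition of $\varpi$. Then
\eqref{eq:Ht} holds again, and
\begin{equation}\label{eq:b}
 \int_0^\infty\mathfrak b\le C,\qquad \int_8^\infty\mathfrak b\le CU^{-\vartheta}.
\end{equation}
By \eqref{eq:widths}, the ratios $L_j/L_j'$ and $L_j'/L_j$ are bounded
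on $J$, uniformly in $U$. So the potential that each wave exerts on the
other also satisfies \eqref{eq:Ht}.

\smallbreak
\noindent{\bf Step 2: almost commutation.}
The function $\varpi$ is a norm, and
$|\omega(\zeta,\tilde\zeta)|\le\varpi(\zeta)\varpi(\tilde\zeta)$. Since
$|e^{i\omega}-1|\le2|\omega|^\vartheta$, we infer
\begin{equation}\label{eq:comm}
 [S\tilde S]\le[S]\norm{\tilde S}_2+\norm S_2[\tilde S],\qquad
 \norm{S\tilde S-\tilde SS}_2\le2[S][\tilde S].
\end{equation}
If $S$ is unitary, then
\[
 \langle e^{-i\zeta}Sf,Sf\rangle-\langle e^{-i\zeta}f,f\rangle
 =\langle(e^{-i\zeta}S-Se^{-i\zeta})f,Sf\rangle .
\]
The commutator brings the factor
$\varpi(\zeta)^\vartheta\varpi(\tilde\zeta)^\vartheta$, where
$\tilde\zeta$ is the variable of integration in $S$. The bilinear
version of \eqref{eq:Ht} therefore gives
\begin{equation}\label{eq:frozen}
 \norm{H_t(Sf)-H_t(f)}_2\le CU^{-\vartheta/2}\mathfrak b(t)\,[S]\,\norm S_2\norm f_{X_2}^2 .
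\end{equation}

We choose the datum so as to cancel in advance the phase that the probe
creates on itself:
\[
 \Fin(y)=\chi(y)\,e^{i\chi(y)^2\overline H}g,\qquad
 \overline H=\int_0^2H_t(g)\,dt .
\]
It is a Schwartz function, as $\overline H\in\A_m$ for all $m$. The two
profiles are
\[
 S(t,y)e^{i\chi^2\overline H}\chi g\quad\text{and}\quad S'(t,y)F'(y).
\]
The propagators $S,S'$ are unitary, and are generated by the total
potentials, denoted by $H,H'$. Let $H^0,H'^0$ be the potentials computed
from the constant profiles $\chi g$ and $F'$. By Step~1,
$\int\sup_y(\norm{H^0}_2+\norm{H'^0}_2)\,dt\le A$, with $A$ independent
of $U$ and $F'$.

As long as the same integral for $H,H'$ is at most $A+1$, we obtain
successively:
\begin{itemize}
\item $\norm S_2+\norm{S'}_2\le C$, by the Dyson series;
\item $\int\sup_y([H]+[H'])\,dt\le CU^{-\vartheta/2}$, by \eqref{eq:Ht};
\item $[S]+[S']+[e^{i\chi^2\overline H}]\le CU^{-\vartheta/2}$, by
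 \eqref{eq:comm};
\item $\int\sup_y(\norm{H-H^0}_2+\norm{H'-H'^0}_2)\,dt\le CU^{-\vartheta}$,
 by \eqref{eq:frozen}.
\end{itemize}
For $U$ large, a continuity argument proves (1), with a bound
independent of $U$. Then (3) follows from the second estimate in
\eqref{eq:b}, by another continuity argument.

By \eqref{eq:comm}, reordering the factors in the Dyson series of
$S(2,y)e^{i\chi^2\overline H}$ costs $O(U^{-\vartheta})$ in total. The
self-interaction then cancels. The profile of the probe at time $2$ is
thus
\begin{equation}\label{eq:out}
 \chi(y)e^{-i\Theta_y}g+O(U^{-\vartheta})\ \text{ in }X_2,\qquad
 \Theta_y=\int_JW(t,\cdot,y)^t\,dt,
\end{equation}
where $W=V_\infty[|\cT(e^{it\Delta'/2}F')|^2]$. If $F'=0$, then
$\Theta_y=0$. By Galilean invariance, $e^{i\kappa_1Z}$ commutes with the
flow of the profile, which proves the second part of (2).

\smallbreak
\noindent{\bf Step 3: the deflection.}
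Constants are now independent of $\Gamma$, $U\ge U_0(\Gamma)$ and
$\delta\le1$. They may depend on $B$ and $\kappa_2$. Let $y\in Q$, and
$|\xi|_*^2=\sum L_j'^2|\xi_j|^2$. Lemma~\ref{lem:pot}, with
$(b_0,b_1,b_2)=(\beta-3,1,2)$, gives
\begin{equation}\label{eq:W}
 \int_J\int|\widehat W|(1+|\xi|_*)^2\,d\xi\,dt
 \le C|J|M\Gamma^{2-\beta}(\Gamma^3U)^{-2}\le C\Gamma^2 .
\end{equation}
By \eqref{eq:widths}, $|\xi\cdot x'(t)|\le C\Gamma^{-2}|\xi|_*$. So
Lemma~\ref{lem:kick} applies to $\Theta_y$, with $A=C$,
$\varepsilon=C\Gamma^{-2}$, and
\[
 \zeta_*=\int_J\nabla'W(t,0,y)\cdot x'(t)\,dt .
\]
The components of $\zeta_*$ in $E_1$ and $E_2$ are $O(1/\Gamma)$,
because $L_j/L_j'\le C\Gamma^{-3}$ for $j=1,2$. By the symmetry of
$F'$, the vector $\nabla_{x_0}W(t,0,y)$ is parallel to $e$. Therefore,
\begin{equation}\label{eq:kappa}
 \begin{gathered}
 \norm{e^{-i\Theta_y}g-e^{i\theta(y)}e^{i\kappa(y)Z}g}_{X_2}\le\frac C\Gamma,\\
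 \kappa(y):=-\frac1\Gamma\int_Je\cdot\nabla'W(t,0,y)\,dt .
 \end{gathered}
\end{equation}

By the bilinear version of \eqref{eq:W}, replacing $F'$ by
$\chi e^{i\theta'}e^{i\kappa'Z}g$ changes $\kappa(y)$ by $O(\delta)$.
After this replacement, the density of the signal is a Gaussian in
$x'$, with widths $L_j'$ and center
$\frac12\kappa'\Gamma(4t-1)e$. For $y\in Q$, its mass is a constant
times $\chi_0\big(4(w(t-1)-y_1)/\varrho\big)^2$, since
$\chi_0(y_2/\varrho)=1$. Write $\nabla'W(t,0,y)$ as a Fourier integral,
and rescale $\xi_j$ by $L_j'$. Dominated convergence gives, as
$\Gamma\to\infty$,
\begin{equation}\label{eq:map}
 \kappa(y)=-\varsigma c_1B\int h(\kappa')\,dP_y+O(\delta)+o(1).
\end{equation}
Here $c_1>0$ depends only on $n,\g,\varrho,\chi_0$, the measure $P_y$ is
a probability on $Q$, and
\[
 h(\kappa)=\int_{E_0\oplus E_1}|\xi|^{\beta-d}\,(\xi\cdot e)
 \sin(\kappa\,\xi\cdot e)\,e^{-|\xi|^2/2}\,d\xi .
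\]
The function $h$ is odd and bounded. Writing $|\xi|^{\beta-d}$ as a
positive superposition of Gaussians, we see that $h'(0)>0$, and that
$h(\kappa)>0$ for $\kappa>0$.

We can now fix the parameters. Choose $B$ such that $c_1Bh'(0)=3$. Set
$\kappa_2=2c_1B\sup h$, and take $\kappa_1$ so small that
$c_1Bh\ge2\kappa_1$ on $[\kappa_1,\kappa_2]$. The main term in
\eqref{eq:map} has a constant sign, and its modulus lies in
$[2\kappa_1,\kappa_2/2]$. For $F\in\cC_\delta$, we also have
\[
 \langle e\cdot D'F,F\rangle=\Gamma\Big(\int\chi^2\kappa\,dy+O(\delta)\Big).
\]
We choose $\delta$ small, then $\Gamma$ large, then $U$ large. This
gives (4), and (2) follows from \eqref{eq:out}, \eqref{eq:kappa} and
\eqref{eq:map}. \qed

\section{Approximate solution}\label{sec:app}

The parameters of \S\ref{sec:model} are now fixed. We keep the levels
$k_0\le k\le K$. Constants are independent of $k$, $K$, and of $k_0$
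large enough, and $o(1)$ refers to $k_0\to\infty$.

\subsection{Geometry}
Let $I_k=[T_k/2,2T_k]$. These intervals are consecutive.

\begin{lemma}\label{lem:geo}
There is an absolute constant $c>0$ such that, with
$r_k(t)=cw\varrho^k(1+t/T_k)$,
\[
 |Y_j(t)-Y_k(t)|\ge10\big(r_j(t)+r_k(t)\big),\qquad j>k,\quad t\ge0,
\]
unless $j=k+1$ and $t$ is an interior point of $I_k$.
\end{lemma}

\begin{proof}
By scaling, take $k=0$. Then $Y_j-Y_0=w(tP_j'-P_j)$, where
\[
 P_j=\frac{1-(i\varrho)^j}{1-i\varrho},\qquad
 P_j'=\frac{1-(4i\varrho)^j}{1-4i\varrho}.
\]
We have $|P_j|\approx1$ and $|P_j'|\approx(4\varrho)^j$. The case $j=1$
is clear, as $P_1=P_1'=1$. Let $j\ge2$, and recall that
$0.5<\varrho\le0.51$. The argument of $(1-i\varrho)/(1-4i\varrho)$ lies
in $[\pi/6,\pi/4]$. The number $(1-(4i\varrho)^j)/(1-(i\varrho)^j)$ is
real for even $j$. For odd $j$, the modulus of its argument lies in
$[5\pi/12,\pi/2]$. So the angle between $P_j$ and $P_j'$ is at least
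$\pi/6$, and $|tP_j'-P_j|\gtrsim1+(4\varrho)^jt$.
\end{proof}

We may assume $cw\ge10$. Let $\mathcal B_k(t)$ be the ball with center
$(0,Y_k(t))$ and radius $r_k(t)$. Let $\Xi$ denote a radial cutoff
function, equal to $1$ on the unit ball and supported in the ball of
radius $2$. Set $\Xi_k=\Xi\big((x-(0,Y_k))/r_k\big)$, and define
$\tilde\Xi_k$ in the same way with $2r_k$.

\subsection{The reduced system}
We group the levels into \emph{clusters}. For $t\in I_k$,
$k_0-1\le k\le K$, the levels $k$ and $k+1$ form a \emph{pair}; a
missing level is set to zero. Every other level is a \emph{single}
cluster. The cutoff $\Xi_\cl$ of a cluster $\cl$ is $\Xi_k$ for a
single level, and $1-(1-\Xi_k)(1-\Xi_{k+1})$ for the pair. We define
$\tilde\Xi_\cl$ likewise, and set
\[
 \app=\sum_\cl\Xi_\cl u_\cl,\qquad
 \ext_\cl=\tilde\Xi_\cl\,V\Big[\sum_{\cl'\ne\cl}|\Xi_{\cl'}u_{\cl'}|^2\Big].
\]
By Lemma~\ref{lem:geo}, the terms of $\app$ have disjoint supports. A
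single cluster solves the Hartree equation with the additional
potential $\ext_\cl$. We keep the notation $\ext$ after rescaling. The
initial data are
\begin{equation}\label{eq:data}
 \psi_k(0)=\Xi(2x'/\ell_k)\Fin\quad(k<K),\qquad
 \psi_K(0)=\Xi(2x'/\ell_K)e^{i\kappa_1Z}\Fin .
\end{equation}

As usual in weakly nonlinear geometrical optics (see e.g.\ \cite{CDS}),
we seek the pair in the form $\sum_{j\in\Z}a_je^{ij\varphi}$, in the
variables of level $k$. Thus $a_0$ is the probe, $a_1$ is the signal,
and the other $a_j$ are harmonics. The Hartree equation with potential
$\ext$ holds if, for all $j$,
\begin{multline}\label{eq:pair}
 \Big(i\d_\tau+ijw\d_{y_1}+\frac12\Delta'-\frac{j(j-1)}2w^2\ell^2\Big)a_j\\
 =\Big(V_\infty\Big[\sum_i|a_i|^2\Big]+\ext\Big)a_j+\cR_j(a),
\end{multline}
where
\[
 \cR_j(a)=-\frac{\Delta_ya_j}{2\ell^2}
 +(V_\ell-V_\infty)\Big[\sum_i|a_i|^2\Big]a_j
 +\sum_{l\ne0}V_{\ell,l}\Big[\sum_ia_{i+l}\bar a_i\Big]a_{j-l},
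\]
and $V_{\ell,l}=\varsigma M\big(|D'|^2+|\ell^{-1}D_y+lw\ell e_1|^2\big)^{(\beta-d)/2}$.

For $p\ge2$ and $r\in\N^2$, we use the norms
\[
 \norm a_{p,r}=\sum_{j}\sum_{\alpha\le r}\sup_y\Big(
 \norm{\d_y^\alpha a_j(y)}_{X_p}+(1+|j|+|y|)^{p-2}\norm{\d_y^\alpha a_j(y)}_{X_2}\Big).
\]
To be bounded in all of them means to be bounded in $\Sch(\R^n)$, with
rapid decay in $j$. The left hand side of \eqref{eq:pair} generates a
group which is bounded in each of these norms on bounded time
intervals, uniformly in $\ell$.

The symbols of $V_\ell-V_\infty$ and of $V_{\ell,l}$, $l\neq0$, are
bounded by
\[
 C\ell^{-1}(1+|\eta|)\,|\xi'|^{\beta-d}\big(|\xi'|+|\xi'|^{-1}\big).
\]
We apply Lemma~\ref{lem:pot} with $b=\beta\pm1$, and control the Fourier
transform in $y$ by a fixed number of weights and derivatives. This
gives an integer $m_1$ such that, for all $p$ and $r$,
\[
 \norm{\cR(a)}_{p,r}\le C_{p,r}\,\ell^{-1}\big(1+\norm a_{p+m_1,r+(m_1,m_1)}\big)^3 .
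\]
We remove this loss by a truncation. Let $\Lambda=\ell^{\varepsilon_0}$
and $(\Pi a)_j=\mathbf 1_{|j|\le\Lambda}\Xi(D/\Lambda)\Xi(x/\Lambda)a_j$.
The operator $\Pi$ gains one unit in $p$, $r_1$ or $r_2$ at the price of
a factor $\Lambda$. Let $\tilde\cR$ be obtained from $\cR$ by
multiplying the sum over $l\ne0$ by a smooth function of $\tau$, equal
to $0$ near $\tau=1/2$ and to $1$ for $\tau\ge2/3$. If $\varepsilon_0$
is small enough in terms of $m_1$, then
\begin{equation}\label{eq:R}
 \norm{\tilde\cR(\Pi a)}_{p+1,r+(1,1)}\le C_{p,r}\,\ell^{-1/2}\big(1+\norm a_{p,r}\big)^3 .
\end{equation}

In the reduced system, the pair solves \eqref{eq:pair} with
$\tilde\cR(\Pi a)$ in place of $\cR(a)$. At $\tau=1/2$, $a_0$ and $a_1$
are given by the two levels, and the harmonics vanish. At $\tau=2$, we
keep $a_0$ and $a_1$ and discard the harmonics. This system involves
finitely many clusters, and is locally solvable in the Schwartz class
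by Picard iteration. It preserves the reflection symmetry in the
definition of $\cC_\delta$.

\subsection{Uniform bounds}

\begin{proposition}\label{prop:bounds}
For $k_0$ large, the reduced system has a solution on $[0,1]$. The
profiles of the single levels are bounded in $\Sch(\R^n)$, and $a$ is
bounded in all the norms $\norm\cdot_{p,r}$. Moreover,
$G_k=e^{-i\Delta'}\psi_k(2)$ satisfies
\begin{equation}\label{eq:G}
 \mathbf 1_QG_k\in\cC_\delta,\qquad
 \norm{\mathbf 1_{\R^2\setminus Q}G_k}_{L^\infty_yX_2}=o(1).
\end{equation}
\end{proposition}

\begin{proof}
{\bf External potentials}. We argue by continuity in time. Assume that
$\norm{\Xi_\cl u_\cl}_{L^2}^2\le\ell_{k_0}^{1/2}\ell_j^2R_j^{\g-2}$
whenever $\cl$ contains level $j$. The bounds obtained below imply this
inequality with $\ell_{k_0}^{1/2}$ replaced by a constant, which closes
the argument. If $\cl$ contains level $k$, Lemma~\ref{lem:geo} gives, in
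the original variables,
\begin{equation}\label{eq:ext}
 |(r_k\nabla)^\alpha\ext_\cl|\le C_\alpha\ell_{k_0}^{1/2}\,\mathsf e_k(t),\qquad
 \mathsf e_k=\sum_{j\ne k}\frac{\ell_j^2R_j^{\g-2}}{(r_j+r_k)^\g}.
\end{equation}
Since $r_j\approx\ell_jR_j+t\ell_j/R_j$,
\begin{equation}\label{eq:e}
 \int_0^\infty\mathsf e_k\,dt+\sup_{t}t\,\mathsf e_k
 \lesssim\sum_{j>k}\frac{\ell_jR_j^{\g-1}}{(\ell_kR_k)^{\g-1}}
 +\sum_{j<k}\frac{\ell_j^{3-\g}R_k}{\ell_kR_j}\lesssim\frac1{\ell_k}.
\end{equation}
The potential $\ext_\cl$ is supported in a set of diameter $O(r_k)$, and
$r_k$ dominates all the widths of level $k$. It therefore acts on the
profile of a single level, or on $a$, with a norm whose time integral
is $O(\ell_k^{-1/2})$ in each of the spaces that we use.

\smallbreak
\noindent{\bf Single levels}. The symbol of $V_\ell$ is bounded by
$M|\xi'|^{\beta-d}$. By Lemma~\ref{lem:pot}, the nonlinearity in the
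equation for the profile $F$ is bounded in $X_m(\R^n)$ by
\[
 C_m(1+\tau)^{-\beta}\norm F_{X_0(\R^n)}^2\norm F_{X_m(\R^n)},
\]
uniformly in $\ell\le\infty$. For fixed $\tau$, it converges in
$X_0(\R^n)$ as $\ell\to\infty$, uniformly on bounded subsets of $\Sch$.

Consider data bounded in $\Sch$, for which the profile with
$\ell=\infty$ stays bounded in $L^\infty_yX_0$. The same tame estimate
for fixed $y$, applied to successive derivatives in $y$, shows that
this profile stays bounded in $\Sch$. By Gronwall's lemma, the actual
profile is $o(1)$-close to it in $X_0(\R^n)$. It is then bounded in
$\Sch$ by the tame estimate, and $o(1)$-close in $\Sch$ by
interpolation. By Proposition~\ref{prop:model}, this applies to every
level for $\tau\le1/2$.

\smallbreak
\noindent{\bf The pair: lowest norm}. Suppose that
$\mathbf 1_QG_{k+1}\in\cC_\delta$, and that the rest of $G_{k+1}$ has
norm at most $\varepsilon_1$ in $L^\infty_yX_2$. By \eqref{eq:gain},
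\eqref{eq:R} and Gronwall's lemma, $a$ is at distance
$C(\varepsilon_1+o(1))$, in $\norm\cdot_{2,0}$, from the solution to
\eqref{eq:model} with $F'=\mathbf 1_QG_{k+1}$. In particular,
$\norm a_{2,0}\le C$.

For $y\notin Q$, $a_0$ solves a linear equation with a bounded
potential, whose datum and source are $o(1)$. So it is $o(1)$ there.
We choose $\varepsilon_1$ small, then $k_0$ large, and apply
Proposition~\ref{prop:model}(2). We obtain \eqref{eq:G} by downward
induction on $k$, starting from $k=K$, where there is no signal.

\smallbreak
\noindent{\bf The pair: higher norms}. We must check that regularity
does not deteriorate along the chain. Suppose that the incoming signal
is bounded in $\norm\cdot_{p,r}$. Then so is $a$, by \eqref{eq:gain},
\eqref{eq:R} and induction on the order. We claim that $a_0$ is bounded
in $\norm\cdot_{p+1,r}$ and in $\norm\cdot_{p,r+(1,0)}$.

The datum of $a_0$ is bounded in $\Sch$. The first bound thus follows
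from the gain in \eqref{eq:gain} and \eqref{eq:R}. For the second one,
we use the fact that the other waves cross the probe in the direction
$y_1$. Set
\[
 W_1=\sum_{j\ne0}V_\infty[|a_j|^2],\qquad
 \Psi=\sum_{j\ne0}\frac{V_\infty[|a_j|^2]}{jw},\qquad
 \tilde a=\d_{y_1}a_0-i\Psi a_0 .
\]
Write $\tilde\cR_j$ for $\tilde\cR_j(\Pi a)$. From \eqref{eq:pair},
\[
 \d_\tau\Psi+\d_{y_1}W_1=\sum_{j\ne0}\frac1{jw}
 V_\infty\big[\Im\big(2\bar a_j\tilde\cR_j-\bar a_j\Delta'a_j\big)\big].
\]
By \eqref{eq:gain}, this function, $\Psi$, $\nabla'\Psi$ and
$\Delta'\Psi$ are bounded multipliers for $\norm\cdot_{p,r}$. With
$\mathcal L=i\d_\tau+\frac12\Delta'-V_\infty[\sum|a_i|^2]-\ext$, we
compute
\begin{align*}
 \mathcal L\tilde a={}&2V_\infty[\Re(\bar a_0\tilde a)]a_0
 +\Big(\d_\tau\Psi+\d_{y_1}W_1+\d_{y_1}\ext-\frac i2\Delta'\Psi\Big)a_0\\
 &-i\nabla'\Psi\cdot\nabla'a_0+(\d_{y_1}-i\Psi)\tilde\cR_0 .
\end{align*}
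The first term is linear in $\tilde a$, and the others are bounded in
$\norm\cdot_{p,r}$. Gronwall's lemma proves the claim.

The map $\cT$ exchanges the roles of $r_1$ and $r_2$. So after finitely
many collisions, the bound in $\norm\cdot_{2,0}$ implies a bound in any
given norm. For the levels close to $K$, we start instead from the pair
with no signal, which is bounded in all norms.

\smallbreak
Finally, at $\tau=8$, each level is bounded in $\Sch$, and is close to
the solution of the model problem. Proposition~\ref{prop:model}(3)
shows that the argument for single levels applies for $\tau\ge8$.
\end{proof}

From now on, \eqref{eq:ext} holds without the factor
$\ell_{k_0}^{1/2}$.

\begin{lemma}\label{lem:time}
All the derivatives $\d_\tau^ia$ are bounded in all the norms
$\norm\cdot_{p,r}$.
\end{lemma}

\begin{proof}
We prove the following three statements on $I_k$, by induction on $i$.
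\begin{enumerate}
\item[(a)] If $F_j$ is the profile of a single level, then
 $(t\d_t)^iF_j$ is bounded in $\Sch$.
\item[(b)] In the moving frame of $\cl$, $(t\d_t)^i\ext_\cl$ satisfies
 \eqref{eq:ext}.
\item[(c)] $\d_\tau^ia$ is bounded in all norms.
\end{enumerate}
They hold for $i=0$. Assume them up to the order $i-1$.

Let $\zeta=\xi\cdot x(\tau)$. Applying $\tau\d_\tau$ to $e^{i\zeta}$
multiplies it by a first order differential operator, whose
coefficients are constant in $x$ and $O(|\zeta|+|\zeta|^2)$. In
Lemma~\ref{lem:pot}, this only increases $m$. Moreover,
$\tau(1+\tau)^{-\beta}$ and $t\,\mathsf e_j$ are bounded. We obtain (a)
by differentiating the equation for $F_j$.

The potential that a single level $j$ creates at a point of the moving
frame of $\cl$ is the integral of $|u_j|^2$ against a function $\Phi$.
In the moving frame of level $j$, $\Phi$ is supported in a ball of
radius $2r_j$. Since $t|v_l|\lesssim r_l$ for all $l$,
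\[
 |(t\d_t)^i(r_j\nabla)^\alpha\Phi|\lesssim(r_j+r_\cl)^{-\g},
\]
where $r_\cl$ is the radius of a level in $\cl$. We expand $\Phi$ in a
Fourier integral, and differentiate
$\langle e^{i\zeta}F_j,F_j\rangle$ as above. This proves (b) for the
contribution of the single levels, and in particular when $\cl$ is the
pair.

Near $\tau=1/2$, only $a_0$ and $a_1$ are nonzero, and the large term
in \eqref{eq:pair} vanishes for them. So $\d_\tau^ia$ is bounded there.
It solves a linear equation with the same left hand side as
\eqref{eq:pair}, and with bounded coefficients and source. This gives
(c).

It remains to treat the contribution of the pair in (b). Its density is
the sum of the terms $a_j\bar a_le^{i(j-l)\varphi}$. For $j\ne l$, a
time derivative costs $|j-l|\ell^2$, and an integration by parts in
$y_1$ gains the inverse factor. So (b) follows from (c).
\end{proof}

\subsection{Localization}
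We say that a function is $O(\ell^{-N})$ \emph{off} a set if this bound
holds in $L^2$, for the function and all its derivatives, outside any
fixed neighborhood of the set. Neighborhoods are measured in the
variables $(x'/\ell,y)$. The function is \emph{negligible} if this holds
for all $N$.

Let $\psi$ solve $i\d_\tau\psi+\frac12\Delta_\ell\psi=W\psi+f$, with $W$
real, and let $\chi_1$ be a cutoff function in $(x'/\ell,y)$. Then
\begin{equation}\label{eq:flux}
 \frac d{d\tau}\norm{\chi_1\psi}_{L^2}\le\frac C\ell
 \norm{\nabla\psi}_{L^2(\operatorname{supp}\nabla\chi_1)}+\norm{\chi_1f}_{L^2}.
\end{equation}
Our functions are bounded in all Sobolev spaces. By interpolation, an
$L^2$ bound therefore gives a bound on the derivatives, with an
arbitrarily small loss in the exponent.

\begin{lemma}\label{lem:loc}
For all $m$ and $N$, a single level has $H^m$ norm
$O\big((\min(\tau,1)/\ell)^N\big)$ outside $\mathcal B_k$, in its own
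variables. The pair is negligible outside
$\mathcal B_k\cup\mathcal B_{k+1}$, and solves \eqref{eq:pair} up to a
negligible error. At $\tau=2$, the harmonics are negligible, and $a_0$
and $a_1$ are negligible outside their respective balls.
\end{lemma}

\begin{proof}
The datum \eqref{eq:data} is supported in
$\Omega=\{|x'|\le\ell,\ y\in Q\}$. We iterate \eqref{eq:flux} with
nested cutoff functions. For $\tau\le1/2$, this shows that $\psi_k$ is
$O((\tau/\ell)^N)$ off $\Omega$, for all $N$.

Consider the pair. By Proposition~\ref{prop:bounds} and
Lemma~\ref{lem:time}, we may remove $\Pi$ up to a negligible error. Let
$Q_0=\R^d\times Q$, and let $Q_1(\tau)$ be the corresponding moving set
for the signal. We claim that for $\iota\in\{0,1\}$,
\begin{equation}\label{eq:claim}
 a_j\text{ is negligible off }Q_\iota,\qquad\text{for all }j\ne1-\iota,
\end{equation}
with time derivatives included, and with rapid decay in $j$.

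Suppose that these functions are $O(\ell^{-N})$ off $Q_\iota$; this is
true for $N=0$. For $l\ne0$, each product $a_{i+l}\bar a_i$ contains one
of them. By Taylor expansion of its symbol, $V_{\ell,l}$ agrees to any
order, on bounded subsets of $\Sch$, with a differential operator whose
coefficients are $O(\ell^{-2})$. So the sum over $l\ne0$ in $\cR_j$ is
$O(\ell^{-N-2})$ off $Q_\iota$. If $j\ne0,1$, we divide \eqref{eq:pair}
by $j(j-1)w^2\ell^2$, and find that $a_j=O(\ell^{-N-2})$ off $Q_\iota$.
If $j=\iota$, we use \eqref{eq:flux} in the frame of $Q_\iota$, and find
that $a_\iota=O(\ell^{-N-1/2})$ off $Q_\iota$.

In this last step, we need $a_\iota$ to be negligible off $Q_\iota$ at
$\tau=1/2$. For $\iota=0$, this was proved above. For $\iota=1$, it is
the case $\iota=0$ of the previous collision. Thus \eqref{eq:claim}
follows by induction on $N$.

For $\tau\le2/3$ and for $\tau=2$, the sets $Q_0$ and $Q_1$ are far
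apart. The harmonics and the products $a_{i+l}\bar a_i$, $l\ne0$, are
then negligible everywhere. In particular, $\tilde\cR$ may be replaced
by $\cR$. Together with the rapid decay in $x'$, this proves the
statements on the pair.

For $8\le\tau\le\sqrt\ell$, we use \eqref{eq:flux} as in the beginning
of the proof. For $\tau\ge\sqrt\ell$, the bound on the profile gives
\[
 \big\lVert(|x'|/\ell+|y|)^N\d^\alpha\psi_k\big\rVert_{L^2}\le C(1+\tau/\ell)^N,
\]
while the radius of $\mathcal B_k$ in these variables is at least
$10\tau$.
\end{proof}

\subsection{Properties of $\app$}
Let $m$ be the integer such that $\g/2<m\le\g/2+1$. Note that
$m\le n/2$. Set
\[
 t_+=\max(t,T_K),\qquad \bar t=\min(t_+,T_{k_0}).
\]

\begin{proposition}\label{prop:app}
The function $\app$ is smooth on $[0,1]$, except for jumps at the
endpoints of the intervals $I_k$. For all $N$, these jumps are
$O(T_k^N)$ in $H^m$, and the residual
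$\mathsf r=i\d_t\app+\frac12\Delta\app-V[|\app|^2]\app$ satisfies
$\norm{\mathsf r}_{H^m}\le C_N\bar t^{\,N}$ between the jumps. Moreover,
\begin{align}
 \norm{V[|\app|^2]}_{L^\infty}&\le C_0/t_+,\label{eq:typeI}\\
 \norm{\app}_{W^{m,q}}&\le C\,\bar t^{\,-n/2},\qquad
 q\in\Big\{\frac{2n}{n-6},\infty\Big\},\label{eq:Wmq}\\
 \norm{\app}_{H^{s'}}&\le C\sum_{k\ge k_0}\ell_k^{1+s'}R_k^{s_c-s'}=o(1).\label{eq:Hs}
\end{align}
\end{proposition}

\begin{proof}
On the support of $\Xi_\cl$, we have
$V[|\app|^2]=V[|\Xi_\cl u_\cl|^2]+\ext_\cl$. So $\mathsf r$ is the sum,
over the clusters, of
\[
 \big[i\d_t+\tfrac12\Delta,\Xi_\cl\big]u_\cl
 +\Xi_\cl V\big[(1-\Xi_\cl^2)|u_\cl|^2\big]u_\cl,
\]
and of the error in \eqref{eq:pair}. Going back to the original
variables costs a fixed power of $T_k^{-1}$, and $\ell_k^{-1}$ is a
positive power of $T_k$. By Lemma~\ref{lem:loc}, level $k$ thus
contributes $O(\min(t,T_k)^N)$ for all $N$. We sum over $k$. The jumps
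are estimated by the same lemma.

The kernel of $\varsigma V$ is positive, so the cutoffs may be ignored
in \eqref{eq:typeI}. By Lemma~\ref{lem:pot}, a single level contributes
$O\big(T_k^{-1}(1+t/T_k)^{-\beta}\big)$. The pair contributes
$O(1/T_k)$, since it decays rapidly in $x'$, and the integral in $y$ of
the kernel of $V_\ell$ is a constant times $|x'|^{-\beta}$. Summing
gives \eqref{eq:typeI}.

Level $k$ has $L^2$ norm $O(\ell_kR_k^{s_c})$, and each derivative costs
$O(\ell_k/R_k)$. With \eqref{eq:mu}, this gives \eqref{eq:Hs}. Its
profile is a bounded superposition of translated Gaussians, whose
widths at time $t$ are at least of order $t_+/(\ell_kR_k)$. Hence
\[
 \norm{\Xi_ku_k}_{W^{m,q}}\lesssim\Big(\frac{\ell_k}{R_k}\Big)^m\ell_kR_k^{s_c}
 \Big(\frac{\ell_kR_k}{t_+}\Big)^{\frac n2-\frac nq}
 \lesssim\ell_k^{n+1}R_k\,t_+^{-n/2},
\]
because $\frac n2-\frac nq\ge3$ and $s_c+3-m\ge1$. The pair satisfies
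the same bound, since $t\approx T_k$. By \eqref{eq:mu}, we can sum over
$k$.
\end{proof}

\section{Non-uniqueness: proof of Theorem~\ref{thm}}\label{sec:exact}

\subsection{Exact solutions}
Let $u^K$ solve \eqref{eq:H} with datum $\app(0)\in C_0^\infty(\R^n)$.
Since $m>\g/2$, this solution stays in $H^\infty$ as long as its $H^m$
norm is finite (see e.g.\ \cite{MXZ}). The difference $z=u^K-\app$
solves, between the jumps,
\[
 i\d_tz+\frac12\Delta z=V[|u^K|^2]z
 +V\big[2\Re(\overline{\app}z)+|z|^2\big]\app-\mathsf r .
\]
The Cauchy--Schwarz and Hardy inequalities give
\begin{equation}\label{eq:schur}
 \norm{V[\bar fz]f}_{L^2}\le\norm{V[|f|^2]}_{L^\infty}\norm z_{L^2},\qquad
 \norm{V[|z|^2]}_{L^\infty}\le C\norm z_{H^m}^2 .
\end{equation}
Since $V[|u^K|^2]$ is real, \eqref{eq:typeI} implies
\begin{equation}\label{eq:L2}
 \frac d{dt}\norm z_{L^2}\le\frac{2C_0}{t_+}\norm z_{L^2}
 +C\norm z_{H^m}^2+\norm{\mathsf r}_{L^2}.
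\end{equation}

We claim that for $1\le i\le m$, as long as $\norm z_{H^m}\le1$,
\begin{equation}\label{eq:Hi}
 \frac d{dt}\norm z_{H^i}\le C\,\bar t^{\,-n}
 \big(\norm z_{H^{i-1}}+\norm z_{H^m}^2\big)+\norm{\mathsf r}_{H^m}.
\end{equation}
Split $V=V_{\rm lo}+V_{\rm hi}$ with a smooth cutoff at frequency $1$.
The operator $V_{\rm lo}$ maps $L^1$ to $W^{m,n/3}\cap W^{m,\infty}$,
because $\g>3$. The operator $V_{\rm hi}$ gains $n-\g\ge2$ derivatives.
We examine the terms in turn.
\begin{itemize}
\item By \eqref{eq:Wmq}, $V[|\app|^2]=O(\bar t^{\,-n})$ in
 $W^{m,\infty}$. In $V[|\app|^2]z$, the term where all the derivatives
 fall on $z$ does not contribute.
\item The other terms involving $V_{\rm lo}$ are estimated by H\"older's
 inequality, with $q=2n/(n-6)$ in \eqref{eq:Wmq} when the last factor
 is $\app$.
\item We have $\norm{V_{\rm hi}[\overline{\app}z]}_{H^i}\le
 C\,\bar t^{\,-n/2}\norm z_{H^{i-1}}$. We multiply by $\app$, using
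 $q=\infty$ in \eqref{eq:Wmq}.
\item Since $2m>\g$, the product laws in Sobolev spaces show that, for
 some $\varepsilon>0$, $V_{\rm hi}[\overline{\app}z]$ and
 $V_{\rm hi}[|z|^2]$ are bounded in $H^{n/2+\varepsilon}$, by
 $C\,\bar t^{\,-n/2}\norm z_{H^m}$ and $C\norm z_{H^m}^2$ respectively.
 This space is contained in $H^m$ and acts on $H^m$ by multiplication,
 which takes care of the remaining terms.
\end{itemize}
This proves \eqref{eq:Hi}.

Fix $N\ge2C_0+mn+1$, and suppose that
\begin{equation}\label{eq:z}
 \norm{z(t)}_{H^m}\le\bar t^{\,N}
\end{equation}
on some interval starting at $0$. In \eqref{eq:L2}, a source at time
$t$ is amplified at most by $C\,\bar t^{\,-2C_0}$ on $[t,1]$. Taking the
jumps into account, we get $\norm z_{L^2}\le C\,\bar t^{\,2N-2C_0}$. Then
\eqref{eq:Hi} gives, by induction on $i$,
\[
 \norm z_{H^m}\le C\,\bar t^{\,2N-2C_0-mn}\le CT_{k_0}\bar t^{\,N}.
\]
We now fix $k_0$ so large that this improves \eqref{eq:z}. Then $u^K$
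exists on $[0,1]$, and \eqref{eq:z} holds there, for all $K$.

\subsection{Passing to the limit}
By \eqref{eq:Hs} and \eqref{eq:z}, the sequence $u^K$ is bounded in
$C([0,1];H^{s'})$. Its data converge in $H^{s'}$ to
\[
 u_0=\sum_{k\ge k_0}u_k(0),\qquad \psi_k(0)=\Xi(2x'/\ell_k)\Fin .
\]
The terms of this sum are smooth, and their supports shrink to the
origin. So $u_0$ is compactly supported and smooth away from the
origin. It is small in $H^s$ for $k_0$ large, and it is invariant under
the rotations of $E_0$.

By the equation, $\d_tu^K$ is bounded in a Sobolev space of negative
order. Since $s'>1$, the local conservation of mass shows that the mass
of $u^K$ in $\{|x|\ge R\}$ tends to $0$ as $R\to\infty$, uniformly in
$K$ and $t\in[0,1]$. By Ascoli's theorem and interpolation, a
subsequence converges in $C([0,1];H^s)$. Its limit $u$ solves
\eqref{eq:H}, and conserves mass and energy.

\subsection{Symmetry breaking}
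Consider the localized momentum
\[
 \mathbf p_k(u)=\Im\int\Xi_k^2\,\bar u\,\nabla_{x_0}u\,dx\Big|_{t=2T_k}\in E_0 .
\]
By \eqref{eq:G}, Lemma~\ref{lem:loc} and
Proposition~\ref{prop:model}(4), for $k_0\le k\le K$,
\[
 |\mathbf p_k(\app)|\ge M\ell_k^2R_k^{\g-3}\big(c_0-o(1)\big).
\]
By \eqref{eq:z}, replacing $\app$ by $u^K$ changes $\mathbf p_k$ by
$O(T_k^N)$, which is much smaller, since $N>n$. Letting $K\to\infty$,
we conclude that $\mathbf p_k(u)\ne0$ for all $k\ge k_0$.

For any rotation $O$ of $E_0$, the function $u\circ O$ solves
\eqref{eq:H} with the same datum $u_0$, and it is the limit of the
smooth solutions $u^K\circ O$. The cutoff $\Xi_k$ is invariant, so
\[
 \mathbf p_k(u\circ O)=O^{-1}\mathbf p_k(u).
\]
Given $T>0$, take $k$ with $2T_k\le T$. As $\dim E_0\ge2$, this vector
takes uncountably many values. Theorem~\ref{thm} is proved.

\smallbreak
To obtain Corollary~\ref{cor:inst}, choose $O$ such that
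$u\circ O\ne u$, and alternate between $u^K$ and $u^K\circ O$ along the
convergent subsequence.

\section{Proof of Proposition~\ref{prop:uniq}}\label{sec:uniq}

Let $u$ and $\tilde u$ be two solutions in $C([0,T];H^{s_c})$ with the
same datum. By continuity, it suffices to prove that $z=u-\tilde u$
vanishes for small times. Since $s_c\ge1$, the quantity
\[
 \norm z_*=\norm z_{L^\infty([0,T];L^2)}+\norm z_{L^2([0,T];L^{2n/(n-2)})}
\]
is finite. Let $q=2n/(n-\g+2)$, so that $H^{s_c}\subset L^q$. The
Hardy--Littlewood--Sobolev inequality gives
\[
 \norm{V[f_1\bar f_2]z}_{L^{\frac{2n}{n+2}}}+\norm{V[\bar f_1z]f_2}_{L^{\frac{2n}{n+2}}}
 \le C\norm{f_1}_{L^q}\norm{f_2}_{L^q}\norm z_{L^{\frac{2n}{n-2}}}.
\]
Given $\varepsilon>0$, there is $f\in\Sch(\R^n)$ such that, for $T$
small, $u-f$ and $\tilde u-f$ have norm at most $\varepsilon$ in
$L^\infty([0,T];L^q)$.

The difference of the nonlinearities is a sum of trilinear terms, each
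of which contains one factor $z$. The terms with a factor $u-f$ or
$\tilde u-f$ are bounded by $C\varepsilon\norm z_*$ in
$L^2([0,T];L^{2n/(n+2)})$. By the first inequality in \eqref{eq:schur},
the terms with two factors $f$ are bounded by $C_fT\norm z_*$ in
$L^1([0,T];L^2)$. The endpoint Strichartz estimate \cite{KT} yields
$\norm z_*\le(C\varepsilon+C_fT)\norm z_*$. We take $\varepsilon$ small,
then $T$ small, and conclude that $z=0$.

\end{document}
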